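\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Uniform bounds for self maps of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\te}{\otimes}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\mc}{\mathcal}
\newcommand{\hh}{\hat{h}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\maketitle

\section{Introduction} \label{sec:intro}

Let $f$ be a self map of $\bP^N$ over a number field, given by forms of
degree $d>1$. By Northcott's theorem, only finitely many rational points
have an image of height at most $c$, and only finitely many have canonical
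height at most $c$. The usual bounds for these two numbers get worse as the
coefficients of $f$ grow. Fakhruddin asked \cite[Questions 3.5, 3.6]{fak}
whether, up to a factor $e^{o(c)}$, no map has more such points than the
$d$-th power map. For points of canonical height $0$, the existence of any
uniform bound is already the conjecture of Morton and Silverman \cite{ms}.
He also asked \cite[Question 3.1]{fak} whether only finitely many rational
points can be pulled back indefinitely through an arbitrary sequence of
maps of degree $d$. Only the weakest of his questions was shown in
\cite{fak} to follow from Lang's conjecture.

We prove that Vojta's inequality for the canonical class gives a positive
answer to both counting questions in every dimension, with constants which
depend on the field only through its degree (Theorem \ref{thm:count}). It
also answers the question on sequences for $N=1$, with a bound independent
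of the sequence (Theorem \ref{thm:tower}). In particular, the number of
rational periodic points of a composite of rational functions of bounded
degree is bounded independently of the number of factors.

Two limitations should be stated at once. The question on sequences remains
open for $N>1$. Also, Vojta's inequality is a hypothesis throughout. An
explicit form of it over $\Q$ is quoted as a theorem of a recent formal
development in \cite[Theorem 3.2]{ten}; see also \cite[\S 1.3]{wu}. We have
not checked that development. Granting it, our results are unconditional,
with $k=\Q$ in the case of sequences.

Earlier work has mostly concerned preperiodic points. Benedetto
\cite{benedetto} bounded their number for polynomials in terms of the number
of bad primes, and Looper \cite{looper} obtained a uniform bound for
polynomials from a consequence of Vojta's conjecture. Recently R.~Zhang
\cite{zhang} proved an unconditional bound for $z^d+c$, $d \geq 4$, over each
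number field, and Ji and Xie \cite{jixie} treated one-parameter families
over complex function fields.

The results are stated in Section \ref{sec:2}. In Section \ref{sec:3} we
apply Vojta's inequality to fibre powers of a family of maps. The main point
is that adjoint linear systems let one divide a height by the degree of the
map, at a cost which does not grow with the number of points. In Section
\ref{sec:4} we deduce that a map with enough small points has small height in
suitable coordinates. Section \ref{sec:5} contains the sieve argument which
gives the sharp exponents, and Section \ref{sec:6} deals with sequences.

\section{} \label{sec:2}

For a number field $k$, let $h_k$ be the standard logarithmic height
\emph{relative to $k$}, i.e.~$[k:\Q]$ times the absolute height. A self map
$f$ of $\bP^N_k$ has degree $d$ if it is a morphism defined by forms of degree
$d$ over $k$. Its canonical height is
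$h_{k,f}=\lim d^{-j}\,h_k\circ f^j$. We denote the following statement by
$V(k)$.

\begin{conj}[Vojta {\cite[Conjecture 3.4.3]{vojta}}, with empty divisor]
Let $W$ be a smooth projective variety over $k$, $A$ a big divisor on $W$ and
$\ep>0$. Then $h_{K_W}(P)\leq \ep\, h_A(P)+O(1)$ for all $P\in W(k)$ outside
a proper closed subset of $W$.
\end{conj}

\begin{thm} \label{thm:count}
Assume $V(\Q)$. Given $N,n\geq 1$, $d\geq 2$ and $\ep>0$, there is a constant
$C$ such that for every number field $k$ of degree at most $n$, every self map
$f$ of $\bP^N_k$ of degree $d$ and every $c\geq 0$,
\begin{enumerate}
\item $\#\{x\in\bP^N(k)\mid h_k(f(x))\leq c\}\leq C\,e^{(N+1+\ep)c/d}$,
\item $\#\{x\in\bP^N(k)\mid h_{k,f}(x)\leq c\}\leq C\,e^{(N+1+\ep)c}$.
\end{enumerate}
\end{thm}

For fixed $k$ and $N$, let $N_d(c)$ and $R_d(c)$ be the suprema over $f$ of the
left hand sides of (1) and (2), and let $M(c)$ be the number of points of
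$\bP^N(k)$ with $h_k\leq c$.

\begin{cor} \label{cor:answers}
Assume $V(\Q)$. Then $R_d(c)$ is finite for all $c$, and
\[
\lim_{c\to\infty}\frac{\log M(c)}{\log N_d(c)}=d, \qquad
\lim_{c\to\infty}\frac{\log R_d(c)}{\log M(c)}=1 .
\]
Questions 3.2 and 3.4--3.7 of \cite{fak} have positive answers. The
Morton--Silverman conjecture holds, and hence so does the uniform boundedness
of torsion on abelian varieties.
\end{cor}

\begin{proof}
By Schanuel's theorem \cite{schanuel}, $\log M(c)=(N+1)c+O(1)$. The power map
shows that $N_d(c)\geq M(c/d)$ and $R_d(c)\geq M(c)$, so the limits follow from
the theorem. These are Questions 3.5 and 3.6. For large $c$ we have
$N_d(c)<M(c)$, so no $f(\bP^N(k))$ contains all the points of height at most
$c$. This answers Questions 3.2 and 3.4.

Preperiodic points have canonical height $0$, so (2) with $c=0$ is the
Morton--Silverman conjecture, and \cite[Corollary 2.4]{fak} then bounds the
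torsion. Finally, let $L$ be an ample symmetric line bundle on an abelian
variety. As in the proof of that corollary, multiplication by $2$ extends to a
self map of degree $4$ of the projective space in which $L^{\te 3}$ embeds the
variety. Applying (2) to it bounds the number of rational points of bounded
canonical height in terms of the degree of $L$ and the dimension, which is
Question 3.7.
\end{proof}

\begin{thm} \label{thm:tower}
Assume $V(k)$. For each $d\geq 2$ there is a constant $C(k,d)$ such that, for
any sequence $f_1,f_2,\ldots$ of self maps of $\bP^1_k$ with degrees between
$2$ and $d$, the inverse limit of
\[
\cdots\stackrel{f_3}{\longrightarrow}\bP^1(k)\stackrel{f_2}{\longrightarrow}
\bP^1(k)\stackrel{f_1}{\longrightarrow}\bP^1(k)
\]
has at most $C(k,d)$ elements.
\end{thm}

Applying this to a periodic sequence gives the following.

\begin{cor}
Assume $V(k)$. A composite of any positive number of self maps of $\bP^1_k$
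with degrees between $2$ and $d$ has at most $C(k,d)$ periodic points in
$\bP^1(k)$.
\end{cor}

\section{} \label{sec:3}

In this section and the next, $k$ is a number field for which $V(k)$ holds, and
$h=h_k$. We use the basic properties of Weil heights \cite[Part B]{hs} without
comment. Fix the following data over $k$:
\begin{itemize}
\item an irreducible projective variety $T\subset\bP^s$ and a hypersurface
section $T_\infty$ of degree $b$, such that $T^\circ=T\setminus T_\infty$ is
smooth and nonempty;
\item a smooth projective morphism $\mc{X}\to T^\circ$ whose generic fibre $X$
is geometrically integral of positive dimension;
\item a line bundle $L$ on $\mc{X}$ which is big on $X$, a morphism
$F:\mc{X}\to\bP^N$ and an isomorphism $F^*\mc{O}(1)\cong L^{\te D}$;
\item an integer $\kappa\geq 1$ such that $V=H^0(X,\omega_X\te L^{\te\kappa})$
has dimension $r\geq 1$ over $k(T)$.
\end{itemize}
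Put $\gamma=b+\dim T+1$. Let $\mc{X}^m$ be the $m$-th fibre power over
$T^\circ$. We write its points as $P=(x_1,\ldots,x_m)$ and denote the image of
$P$ in $T$ by $t$.

By equivariant resolution, $\mc{X}^m$ has a smooth projective
compactification $W$ with simple normal crossing boundary, to which the action
of the symmetric group $S_m$, the projection $\pi$ to $T$ and the maps
$F_i(P)=F(x_i)$ all extend. Put $H=\sum_i F_i^*\mc{O}(1)$ and
$A=\pi^*\mc{O}(1)$. Since $(F_1,\ldots,F_m,\pi)$ is generically finite, every
positive combination of $H$ and $A$ is nef and big.

\begin{lem} \label{lem:adjoint}
There is a line bundle $\mc{A}$ on $W$, restricting to
$(\omega_X\te L^{\te\kappa})^{\boxtimes m}$ on $X^m$, such that
\begin{enumerate}
\item $H^0(W,\mc{A})\subset V^{\te m}$ is stable under permutations of the
factors and spans $V^{\te m}$ over $k(T)$;
\item for $P\in\mc{X}^m(k)$,
\[
h_{\mc{A}}(P)\leq h_{K_W}(P)+\frac{\kappa}{D}\sum_i h(F(x_i))+\gamma\, h(t)+O(1).
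\]
\end{enumerate}
\end{lem}

\begin{proof}
If $\sigma$ is a nonzero rational section of $(L^{\te\kappa})^{\boxtimes m}$,
then $\sigma^D$ is a rational section of $\mc{O}_W(\kappa H)$. Put
$\operatorname{div}\sigma=D^{-1}\operatorname{div}(\sigma^D)$. This
$\Q$-divisor is integral on $\mc{X}^m$ and is $\Q$-linearly equivalent to
$(\kappa/D)H$. Let $\mc{G}$ be the sheaf of rational sections for which all
coefficients of this divisor are greater than $-1$. It is $S_m$-equivariant,
and for any $\sigma$ it is isomorphic to
$\mc{O}_W(\lceil\operatorname{div}\sigma\rceil)$. So
$\mc{G}\sim_\Q(\kappa/D)H+\Delta$, where $\Delta$ is supported on the boundary
and has coefficients in $[0,1)$. Set
\[
\mc{A}=\omega_W\te\mc{G}\te\mc{O}_W((\dim T+1)A).
\]
The boundary is the support of $\pi^*T_\infty$, so
$\Delta\leq\pi^*T_\infty$. This gives (2).

By the relative and absolute Kawamata--Viehweg theorems
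\cite[Theorem 1-2-3]{kmm}, the higher direct images of $\omega_W\te\mc{G}$ under
$\pi$ vanish, as does the higher cohomology of $\omega_W\te\mc{G}(jA)$ for
$j\geq 1$. Hence $\pi_*\mc{A}$ is $0$-regular in the sense of
Castelnuovo--Mumford, and so is globally generated. Its generic stalk is
$V^{\te m}$, on which $S_m$ acts by permuting the factors, up to a sign. This
gives (1).
\end{proof}

Choose a basis $v_1,\ldots,v_r$ of $V$ and write
$[x_1,\ldots,x_r]=\det(v_i(x_j))$. If $r\geq 2$, we write a point of $X^{2r}$ as
$\tau=(x,y,B,B')$, where $B$ and $B'$ are $(r-1)$-tuples, and define
\[
z(\tau)=\frac{[x,B]\,[y,B']}{[y,B]\,[x,B']} .
\]
This rational function on $X^{2r}$ does not depend on the basis. For
$X=\bP^1$, $L=\mc{O}(1)$ and $\kappa=3$ it is the cross ratio.

\begin{prop} \label{prop:fibre}
Let $m\geq 3$ and $\ep>0$. Each of the following inequalities holds for all
$P\in\mc{X}^m(k)$ outside a proper closed subset, where
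\[
\Theta(P)=\Big(\frac{\kappa}{D}+\ep\Big)\sum_i h(F(x_i))+(\gamma+\ep)\,h(t)+C
\]
and $C$ is a constant independent of $P$.
\begin{enumerate}
\item Suppose $r\geq 2$ and $m=2rl$, and write $P=(\tau_1,\ldots,\tau_l)$. Then
\[
\sum_{j=1}^{l}h(z(\tau_j))\leq\Theta(P).
\]
\item Suppose $k=\Q$. Fix a nonempty affine open $\mc{U}\subset\mc{X}$ with a
system of affine coordinates, one of which, $u$, has nowhere vanishing
differential relative to $T^\circ$. For $P\in\mc{U}^m(\Q)$, let $\Pi$ be the set
of primes $p$ such that the coordinates of all the $x_i$ are $p$-integral and
$u(x_1)\equiv\cdots\equiv u(x_m) \bmod p$. Then
\[
(m-2)\sum_{p\in\Pi}\log p\leq\Theta(P).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Divide each $\tau_j$ into the two groups $(x,B)$ and $(y,B')$.
Antisymmetrisation within each of these $2l$ groups maps $V^{\te m}$ onto the
line $(\bigwedge^r V)^{\te 2l}$. By Lemma \ref{lem:adjoint}(1), $\mc{A}$
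therefore has a global section
\[
g\prod_{j=1}^l[x_j,B_j]\,[y_j,B'_j], \qquad g\in k(T)^*,
\]
where $\tau_j=(x_j,y_j,B_j,B_j')$. Exchanging $x_j$ and $y_j$ for $j$ in any
subset of $\{1,\ldots,l\}$ gives another global section. These $2^l$ sections
define the composite of $(z(\tau_1),\ldots,z(\tau_l))$ with the Segre embedding
of $(\bP^1)^l$. So $\sum_j h(z(\tau_j))\leq h_{\mc{A}}(P)+O(1)$ away from their
zeros. We conclude by Lemma \ref{lem:adjoint}(2) and $V(k)$, applied to $W$ and
the big divisor $H+A$.

(2) The equations $u(x_1)=\cdots=u(x_m)$ define a smooth subscheme of $\mc{U}^m$
of codimension $m-1$. Let $W'\to W$ be a birational morphism, with $W'$ smooth
and projective, which over $\mc{U}^m$ is the blow up of this subscheme. Let
$\mc{E}$ be the closure of the exceptional divisor of that blow up. Then
$K_{W'/W}-(m-2)\mc{E}$ is effective. On spreading out over $\Z$, we see that the
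lift of $P$ meets $\mc{E}$ modulo every $p\in\Pi$ outside a fixed finite set.
Hence, off a proper closed subset,
\[
h_{K_W}(P)+(m-2)\sum_{p\in\Pi}\log p\leq h_{K_{W'}}(P)+O(1).
\]
As $\mc{A}$ has a nonzero section, $h_{\mc{A}}$ is bounded below off a divisor,
and Lemma \ref{lem:adjoint}(2) then bounds $h_{K_W}(P)$ from below. Now apply
$V(\Q)$ to $W'$ and the pullback of $H+A$.
\end{proof}

What matters below is that $\gamma$ does not depend on $m$.

\section{} \label{sec:4}

The subvarieties on which small points accumulate move with the map. To keep
track of them we use ultraproducts.

Fix a nonprincipal ultrafilter on $\mathbb{N}$, and let $\K$ and $\R^*$ be the
ultrapowers of $k$ and $\R$. Heights on $\bP^N(\K)$ take values in $\R^*$. For
$a\geq 1$ in $\R^*$, we write $a'=O(a)$ if $|a'|\leq Ca$ for some real $C$, and
$a'=o(a)$ if this holds for every real $C>0$. Then
\[
\K_a=\{\alpha\in\K\mid h(\alpha)=O(a)\}, \qquad
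\K_a^\circ=\{\alpha\in\K\mid h(\alpha)=o(a)\}
\]
are subfields of $\K$, the second provided that $a$ is infinite.

Varieties over $\K$ are ordinary varieties of finite type. Each is obtained
from a sequence of varieties over $k$ of bounded complexity. A set is
\emph{internal} if it is an ultraproduct of sets. We need two facts.
\begin{itemize}
\item Let $Y$ be geometrically integral and defined over a countable field
$E\subset\K$, and let $S\subset Y(\K)$ be internal and Zariski dense. By
countable saturation, $S$ contains a sequence of independent generic points
over $E$. Such a sequence is itself Zariski dense in $Y$, as one sees by
counting transcendence degrees.
\item A subvariety of $\bP^N_\K$ which has a dense set of points with
coordinates in a subfield is defined over that subfield.
\end{itemize}

By a \emph{polarised variety} $(Y,L)$ we mean a normal, geometrically integral
projective variety over $\K$ of positive dimension, with an ample and globally
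generated line bundle $L$ whose sections map $Y$ birationally onto its image. A
morphism $F:Y\to\bP^N_\K$ has \emph{weight} $D\geq 1$ if
$F^*\mc{O}(1)\cong L^{\te D}$. A basis $\beta$ of $H^0(Y,L)$ gives a morphism of
weight $1$, also denoted by $\beta$. When we say that such data are defined over
a subfield, the coordinates of the target spaces are kept fixed.

Let $\rho:X\to Y$ be a resolution. The sheaf $\mc{K}=\rho_*\omega_X$ is torsion
free of rank one and does not depend on $\rho$. Put
$V_j=H^0(Y,\mc{K}\te L^{\te j})$.

Suppose that $(Y,L,F)$ is defined over $\K_a$. Then it is defined, together
with a resolution, over a finitely generated field $k(T)\subset\K_a$. Spreading
out gives data as in Section \ref{sec:3}, and the inclusion of $k(T)$ gives a
point $t\in T^\circ(\K)$, generic over $k$, with $h(t)=O(a)$. The inequalities
of Proposition \ref{prop:fibre} remain true for $\K$-points, with the same real
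constants. Since $t$ is generic, \emph{they hold for all points of $Y^m(\K)$
outside a proper closed subset of $Y^m$.}

\begin{lem} \label{lem:compare}
Let $F$, $F'$ have weights $D$, $D'$, and suppose that $(Y,L,F,F')$ is defined
over $\K_a$. Then $h(F(x))/D=h(F'(x))/D'+O(a)$, uniformly for $x\in Y(\K)$.
\end{lem}

\begin{proof}
Using Veronese maps we may assume that $D=D'$. The ring
$\bigoplus_j H^0(Y,L^{\te Dj})$ is finite over the subring generated by the
coordinates of $F$. So each coordinate of $F'$ satisfies a monic homogeneous
equation over that subring, with coefficients in $\K_a$. Bounding its roots at
each place and summing gives $h(F'(x))\leq h(F(x))+O(a)$. The other inequality
follows by symmetry.
\end{proof}

\begin{prop} \label{prop:frame}
Let $(Y,L)$ be a polarised variety, let $S\subset Y(\K)$ be internal and Zariski
dense, and let $\theta\in\R^*$ be positive and infinite. Suppose that for every
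real $\ep>0$ there is a morphism $F$, of some weight $D$, such that $(Y,L,F)$ is
defined over $\K_\theta$ and $h(F(x))\leq\ep D\theta$ for all $x\in S$. Then
there are a basis $\beta$ of $H^0(Y,L)$ and a countable field $E\subset\K$ such
that $h(\beta(x))=o(\theta)$ for every $x\in S$ which is generic over $E$.
\end{prop}

\begin{proof}
Choose $\kappa\geq 1$ such that $\mc{K}\te L^{\te\kappa}$ is globally generated.
We first find bases of $V_\kappa$ and $V_{\kappa+1}$ with the required property,
and then pass to $H^0(Y,L)$.

Let $j\in\{\kappa,\kappa+1\}$ and $r=\dim V_j$. For $r=1$ any basis will do, so
assume $r\geq 2$ and let $z$ be the function on $Y^{2r}$ attached to $V_j$. We
claim that, for real $\eta>0$, the set
\[
\Sigma_\eta=\{\tau\in S^{2r}\mid z(\tau)\text{ is defined and }
h(z(\tau))>\eta\theta\}
\]
is not Zariski dense. Suppose it is. Choose $F$ for $\ep=\eta/(4r(j+1))$, and
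apply Proposition \ref{prop:fibre}(1), with $j$ in place of $\kappa$ and $1/D$
in place of $\ep$. Since $\Sigma_\eta^l$ is dense, it contains a point outside
the exceptional set, so
\[
l\eta\theta\leq\frac{j+1}{D}\cdot 2rl\cdot\ep D\theta+(\gamma+1)h(t)+O(1)
=\frac{l\eta\theta}{2}+(\gamma+1)h(t)+O(1).
\]
Here $\gamma$ and $h(t)=O(\theta)$ do not depend on $l$, and $\theta$ is
infinite. This is absurd for large $l$, which proves the claim.

Let $E$ be a countable field over which $Y$, $L$, $V_j$ and the closures of the
sets $\Sigma_{1/i}$, $i\geq 1$, are defined. Every $\tau\in S^{2r}$ which is
generic over $E$ then has $z(\tau)\in\K_\theta^\circ$. Choose in $S$ a point $y$
and $(r-1)$-tuples $B_1,\ldots,B_r$, jointly generic over $E$. The sections
$[\,\cdot\,,B_i]$ form a basis of $V_j$: this is an open condition, and it holds
when the $B_i$ are the $(r-1)$-element subsets of $r$ points with nonzero
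bracket. Rescale the basis so that its members take the same value at $y$, and
let $\Phi_j$ be the rational map which it defines. The affine coordinates of
$\Phi_j(x)$ are the numbers $z(x,y,B_i,B_1)$ for $i\geq 2$. After enlarging $E$,
we therefore find that $\Phi_\kappa(x)$ and $\Phi_{\kappa+1}(x)$ have
coordinates in $\K_\theta^\circ$ for every $x\in S$ which is generic over $E$.

It follows that the closure $Y'$ of the image of $(\Phi_\kappa,\Phi_{\kappa+1})$
is defined over $\K_\theta^\circ$. It is birational to $Y$, because
$V_{\kappa+1}\supset V_\kappa\cdot H^0(Y,L)$. Let $v$, $v'$ be the first members
of the two bases, and consider
\[
\Lambda=\{g\in\K(Y')\mid g\cdot(V_\kappa/v)\subset V_{\kappa+1}/v'\}.
\]
This is a subspace of $V_{\kappa+1}/v'$ cut out by linear conditions defined
over $\K_\theta^\circ$. So it has a basis consisting of rational functions on
$Y'$ defined over $\K_\theta^\circ$.

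On the other hand, $(v'/v)\Lambda$ is the space of rational sections of $L$
which multiply $V_\kappa$ into $V_{\kappa+1}$. Such a section maps
$\mc{K}\te L^{\te\kappa}$ into $\mc{K}\te L^{\te(\kappa+1)}$, by global
generation. Locally it is thus an endomorphism of $\mc{K}$, so it is integral
over $\mc{O}_Y$, and hence regular since $Y$ is normal. Therefore
$(v'/v)\Lambda=H^0(Y,L)$. The resulting basis $\beta$ has the required property,
once $E$ is enlarged to contain the coefficients of the functions just found.
\end{proof}

\begin{cor} \label{cor:map}
Let $F$ be a morphism of weight $D$ on $(Y,L)$ and let $c\geq 1$ in $\R^*$.
Suppose that $h(F(x))=O(c)$, uniformly on an internal Zariski dense set $S$.
Then there is a basis $\beta$ such that $(Y,L,\beta,F)$ is defined over $\K_c$.
\end{cor}

\begin{proof}
For a basis $\beta$, let $\Gamma_\beta$ be the image of $(\beta,F)$ and let
$t_\beta$ be its Chow point for the Segre embedding. Since $Y$ is the
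normalisation of $\Gamma_\beta$, the data $(Y,L,\beta,F)$ are defined over any
field containing the coordinates of $t_\beta$. The function
$\beta\mapsto h(t_\beta)$ is internal and nonnegative, so we may choose $\beta$
for which it is within $1$ of its infimum. Put $\theta=h(t_\beta)+c$. We must
show that $\theta=O(c)$.

If not, then $c=o(\theta)$, and Proposition \ref{prop:frame} applies with the
same $F$ for all $\ep$. For the basis $\beta'$ which it provides, a generic
sequence in $S$ gives a dense set of points of $\Gamma_{\beta'}$ with
coordinates in $\K_\theta^\circ$. So $h(t_{\beta'})=o(\theta)$, contrary to the
choice of $\beta$.
\end{proof}

Now let $\psi:Y\to Y$ be a morphism with $\psi^*L\cong L^{\te q}$, $q\geq 2$.
Let $\hh:Y(\K)\to\R^*$ be the ultraproduct of the corresponding canonical
heights.

\begin{cor} \label{cor:dyn}
Let $c\geq 1$ in $\R^*$, and suppose that the points with $\hh(x)=O(c)$ are
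Zariski dense in $Y$. Then there is a basis $\beta$ such that
$h(\beta(x))=\hh(x)+O(c)$, uniformly for $x\in Y(\K)$.
\end{cor}

\begin{proof}
Define $\Gamma_\beta$ and $t_\beta$ as in the previous proof, using the image of
$(\beta,\beta\circ\psi)$. Again choose $\beta$ with $h(t_\beta)$ within $1$ of
its infimum, and put $\theta=h(t_\beta)+c$. Then $(Y,L,\beta,\psi)$ is defined
over $\K_\theta$. By Lemma \ref{lem:compare},
$h(\beta(\psi(x)))=q\,h(\beta(x))+O(\theta)$ uniformly in $x$. Tate's
telescoping sum gives a real $C_0$ with
\[
|h(\beta(x))-\hh(x)|\leq C_0\theta \quad\text{for all } x\in Y(\K).
\]
So it suffices to show that $\theta=O(c)$.

Suppose not, and put $c'=\sqrt{c\theta}$, so that $c=o(c')$ and $c'=o(\theta)$.
The internal sets $S'=\{\hh\leq c'\}$ and $S=\{\hh\leq qc'\}$ are Zariski dense,
and $S$ contains both $S'$ and $\psi(S')$. The morphism $F=\beta\circ\psi^j$ has
weight $q^j$, and for $x\in S$
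\[
h(F(x))\leq q^{j+1}c'+C_0\theta .
\]
Given $\ep$, this is at most $\ep q^j\theta$ for a large enough integer $j$. So
Proposition \ref{prop:frame} gives a basis $\beta'$ and a field $E$, over which
we may assume $\psi$ to be defined. If $x\in S'$ is generic over $E$ then so is
$\psi(x)$, and both $\beta'(x)$ and $\beta'(\psi(x))$ have height $o(\theta)$.
As before, $h(t_{\beta'})=o(\theta)$, a contradiction.
\end{proof}

\section{} \label{sec:5}

We shall deduce Theorem \ref{thm:count} from Proposition \ref{prop:fibre}(2).
For this we need many points which are congruent modulo a large integer and
still avoid the exceptional set. We impose the congruences one prime at a time,
by means of the next lemma. For a finite family $S$ of vectors in a vector
space, let $\mu(S)$ be the largest proportion of its members which lie in a
hyperplane.

\begin{lem} \label{lem:sieve}
Let $G,Q\geq 1$, and let $S$ be a finite family of vectors in a space of
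dimension $R$, with $|S|\geq 2Q^{2R+1}$. For each $p$ in a nonempty finite set,
let $r_p$ be a map from a subset $S_p\subset S$ to a set with at most $2Q$
elements. Suppose that
\begin{enumerate}
\item each $x\in S$ lies in $S_p$ for at least three quarters of the $p$;
\item for distinct $x,x'\in S$, the proportion of $p$ with $x,x'\in S_p$ and
$r_p(x)=r_p(x')$ is at most $G/Q$.
\end{enumerate}
Then some fibre of some $r_p$ contains a subset $S'$ with
\[
|S'|\geq\frac{|S|}{8Q}, \qquad \mu(S')\leq 64\,G\,\mu(S)+\frac{8}{Q}.
\]
\end{lem}

\begin{proof}
We remove disjoint pieces from $S$ for as long as the remainder $S^{\mathrm{rem}}$
has at least $|S|/2$ members. At each step we choose a subspace $\Lambda$ which
maximises $|S^{\mathrm{rem}}\cap\Lambda|\,Q^{-2\dim\Lambda}$, and remove the
piece $I=S^{\mathrm{rem}}\cap\Lambda$. Comparing $\Lambda$ with the whole space
gives $|I|\geq Q$. Comparing it with its hyperplane sections shows that a
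hyperplane which does not contain $\Lambda$ contains at most $|I|/Q^2$ members
of $I$. The pieces cover at least half of $S$.

Say that $p$ is admissible for a member $x$ of a piece $I$ if $x\in S_p$ and the
fibre of $r_p$ through $x$ contains at most $8G|I|/Q$ members of $I$. By (2), the
number of members of $I$ in this fibre is on average at most
$1+G|I|/Q\leq 2G|I|/Q$. Together with (1), this shows that at least half of the
$p$ are admissible for $x$. So some $p$ is admissible for at least $|S|/4$
points. Let $S'$ be the set of these points in a fibre of $r_p$ which contains
as many of them as possible. Then $|S'|\geq|S|/(8Q)$.

Consider any hyperplane. The pieces whose subspace it contains have at most
$\mu(S)|S|$ members in all, of which at most $8G\mu(S)|S|/Q$ belong to $S'$. The
other pieces have at most $|S|/Q^2$ members in the hyperplane. Dividing by
$|S'|$ gives the bound for $\mu(S')$.
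\end{proof}

For the rest of this section we use the ultrapower $\K$ of $\Q$, and we fix a
positive infinite $c\in\R^*$. If $S$ is an ultraproduct of finite sets, let
$\delta(S)\in[-\infty,\infty]$ be the standard part of $\log|S|/c$.

\begin{prop} \label{prop:count}
Let $(Y,L)$ be a polarised variety, $F$ a morphism of weight $D$, $\lambda>0$ a
real number and $\kappa\geq 1$ an integer with $V_\kappa\neq 0$. Let
$S\subset Y(\K)$ be an ultraproduct of finite sets with $0<\delta(S)<\infty$,
such that $\delta(S\cap Z)<\delta(S)$ for every proper closed subset $Z$ of $Y$.
If $h(F(x))\leq\lambda Dc$ for all $x\in S$, then $\delta(S)\leq\lambda\kappa$.
\end{prop}

\begin{proof}
The set $S$ is Zariski dense. By Corollary \ref{cor:map} and Lemma
\ref{lem:compare}, there is a basis $\beta$ such that $(Y,L,\beta,F)$ is defined
over $\K_c$ and $h(\beta(x))=O(c)$ uniformly on $S$. Let $U\subset Y$ be a
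nonempty smooth affine open subset, defined over $\K_c$, on which $\beta$ is an
embedding. The hypotheses are unchanged if we discard the points of $S$ outside
$U$. Every regular function on $U$ defined over $\K_c$ then has height $O(c)$,
uniformly on $S$.

Let $u_0,\ldots,u_s$ be such functions generating the ring of $U$. Two distinct
points of $S$ give the same value to $u=\sum_j a^ju_j$ for at most $s$ values of
$a$. So $u$ is injective on $S$ for some nonstandard positive integer
$a\leq s|S|^2+1$. As $\delta(S)$ is finite, $a\in\K_c$. Since $u$ is not
constant, we may shrink $U$ and $S$ so that $du$ vanishes nowhere on $U$.
Spreading out over a finitely generated subfield of $\K_c$, we obtain the
situation of Proposition \ref{prop:fibre}(2). The point $t$ and the affine
coordinates of all $x\in S$ have height $O(c)$.

Fix $m\geq 3$ and apply that proposition with $\ep=1/(mD)$. For
$(x_1,\ldots,x_m)\in S^m$ outside a proper closed subset $Z\subset U^m$, we get
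\begin{equation} \label{eq:primes}
(m-2)\sum_{p\in\Pi}\log p\leq(m\lambda\kappa+C_1)\,c,
\end{equation}
where the real number $C_1$ does not depend on $m$. Choose a finite-dimensional
subspace $\mc{V}\subset\K[U]$ such that some nonzero element of $\mc{V}^{\te m}$
vanishes on $Z$, and let $R=\dim\mc{V}$. By evaluation, we regard $S$ as a family
of vectors in the dual of $\mc{V}$. If $S'\subset S$ has $\mu(S')<1$, then $S'$
spans this dual, so $(S')^m\not\subset Z$. The maximum defining $\mu(S)$ is
attained at some nonzero element of $\mc{V}$. The hypothesis on $S$ therefore
gives $\mu(S)\leq e^{-\alpha c}$ for a real $\alpha>0$.

Let $\eta>0$ be a small real number, and put $Q=e^{\eta c}$ and
\[
J=\lfloor\delta(S)/\eta\rfloor-2R-2 .
\]
We apply Lemma \ref{lem:sieve} $J$ times, each time to the set produced by the
previous step. Here $p$ runs over the primes in $[Q,2Q]$ not yet used, $S_p$ is
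the set of points with $p$-integral coordinates, and $r_p(x)=u(x)\bmod p$.

We check the hypotheses of the lemma. There are at least $Q/(2\log Q)$ primes
available. The denominators of the coordinates of a point have $O(c)$ prime
factors, and so has the numerator of $u(x)-u(x')$ for $x\neq x'$. So (1) and (2)
hold with $G=O(c^2)$. Each step lowers $\delta$ by at most $\eta$, so the
condition on the size holds at each of the $J$ steps.

We end with a set $S'$ on which $u$ is integral and constant modulo $J$ distinct
primes, each at least $Q$. It satisfies
\[
\mu(S')\leq(64G)^J\big(e^{-\alpha c}+8J/Q\big)<1 ,
\]
because $J$ is an ordinary integer and $G=e^{o(c)}$. So \eqref{eq:primes}
applies to some point of $(S')^m$, and gives
\[
(m-2)\big(\delta(S)-(2R+3)\eta\big)\leq m\lambda\kappa+C_1 .
\]
Let $\eta\to 0$ and then $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
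Suppose that (1) or (2) fails for some $N,n,d,\ep$. In case (1) we write $dc$ in
place of $c$. For each $i$ there are then $k_i$, $f_i$ and $c_i$ for which the
set to be counted has more than $i\,e^{(N+1+\ep)c_i}$ elements. Increase $c_i$ by
$(\log i)/(N+1+\ep)$. Then $c_i\to\infty$, and we can choose sets
$S_i\subset\bP^N(k_i)$ of exactly $\lfloor e^{(N+1+\ep)c_i}\rfloor$ points, on
which $h_{k_i}(f_i(x))\leq dc_i$ in case (1), and $h_{k_i,f_i}(x)\leq c_i$ in
case (2). We may assume that all the $k_i$ have degree $n$.

The ultraproduct of the $k_i$ is an extension of $\K$ of degree $n$. Let $\Omega$
be the Weil restriction of $\bP^N$ from this extension to $\K$, and let $\phi$ be
the self map of $\Omega$ induced by the $f_i$. The $c_i$ give an infinite
$c\in\R^*$, and the $S_i$ give a set $S\subset\Omega(\K)$ with
$\delta(S)=N+1+\ep$.

Geometrically $\Omega$ is $(\bP^N)^n$. Let $\nu$ be the morphism from $\Omega$ to
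a projective space which sends $(y_0:\cdots:y_N)$ to the coefficients of the norm
of the linear form $\sum y_jT_j$. Geometrically $L=\nu^*\mc{O}(1)$ is
$\mc{O}(1,\ldots,1)$, so $L$ is very ample and $\phi^*L\cong L^{\te d}$. By the
lemmas of Gauss and Gelfond, $h(\nu(y))$ differs from $h_{k_i}(y)$ by an amount
bounded in terms of $n$ and $N$. In particular, the canonical height $\hh$ of
$(\Omega,L,\phi)$ is the ultraproduct of the $h_{k_i,f_i}$.

Let $X_0\subset\Omega$ be an irreducible closed subvariety of least dimension with
$\delta(S\cap X_0)=\delta(S)$. Then $\dim X_0>0$, and every proper closed subset
of $X_0$ gives a smaller value of $\delta$. So $S\cap X_0$ is dense in $X_0$,
which is therefore geometrically integral. Let $X$ be its normalisation, and
replace $S$ by the lift of its intersection with the normal locus of $X_0$. Then
$(X,L)$ is a polarised variety, and $S$ satisfies the hypotheses on $\delta$ in
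Proposition \ref{prop:count}.

We have $V_{N+1}\neq 0$ for $(X,L)$. To see this we may extend scalars. On each
factor of $(\bP^N)^n$ choose an affine chart which meets the image of $X_0$, and
from the resulting affine coordinates select a transcendence basis of the
function field of $X_0$. The product of the differentials of $e\leq N$ affine
coordinates on $\bP^N$ has a pole of order at most $e+1$ along the hyperplane at
infinity. So the product of all the selected differentials gives a nonzero
section of $\omega\te L^{\te(N+1)}$ on any resolution of $X$.

It is now enough to find, for each real $\lambda>1$, a morphism $F$ on $X$ of
some weight $D$ with $h(F(x))\leq\lambda Dc$ on $S$. Proposition \ref{prop:count}
will then give $\delta(S)\leq N+1$, a contradiction. In case (1) we take
$F=\nu\circ\phi$ and $D=d$.

In case (2), the closures of the sets $\bigcup_{j\geq i}\phi^j(X_0)$ form a
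decreasing sequence, so they stabilise. The irreducible components of the limit
are permuted by $\phi$. Let $Y_0$ be one of them, with $\phi^a(Y_0)=Y_0$. The
union of those $\phi^j(X_0)$ which lie in $Y_0$ is dense in $Y_0$. This has two
consequences. First, the $\K$-points with $\hh=O(c)$ are dense in $Y_0$. Second,
some $\phi^{j_0}(X_0)$ lies in $Y_0$ and meets its normal locus.

Let $Y$ be the normalisation of $Y_0$. Then $\phi^a$ lifts to a self map $\psi$
of $Y$, and $\phi^{j_0}$ lifts to a morphism $g:X\to Y$. By Corollary
\ref{cor:dyn} there are a basis $\beta$ of $H^0(Y,L)$ and a real $C_0$ such that
$h(\beta(y))\leq\hh(y)+C_0c$ on $Y(\K)$. The morphism
$F=\beta\circ\psi^j\circ g$ has weight $D=d^{\,j_0+aj}$, and
\[
h(F(x))\leq D\,\hh(x)+C_0c\leq(D+C_0)\,c \quad\text{for } x\in S.
\]
This is at most $\lambda Dc$ when $j$ is large.
\end{proof}

\section{} \label{sec:6}

For a sequence of maps there is no canonical height. We use instead the average
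height of a finite set of backward orbits, in the best coordinate available at
each stage.

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Suppose that for each $i\geq 4$ some sequence has $i$ distinct elements in its
inverse limit. Their components at a sufficiently deep level are distinct, and
then they are distinct at all deeper levels. After discarding finitely many
levels, we thus have sets $S_{i,0},S_{i,1},\ldots$ of $i$ points of $\bP^1(k)$,
each mapped bijectively to the one before. Put
\[
\Psi_i(j)=\inf_{g\in PGL(2,k)}\ \frac{1}{i}\sum_{x\in S_{i,j}}h(g(x)).
\]
Discarding more levels, and changing the coordinate at level $0$, we may assume
that the average height $c_i$ of $S_{i,0}$ satisfies
\begin{equation} \label{eq:min}
c_i\leq\Psi_i(j)+2 \quad\text{for all } j\geq 0 .
\end{equation}
Half the points of $S_{i,0}$ have height at most $2c_i$, so $c_i\to\infty$ by
Northcott's theorem.

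Pass to the ultrapower $\K$ of $k$. The $c_i$ give an infinite $c$, and the sets
$S_{i,5}$ give an infinite set $S\subset\bP^1(\K)$. The composites
$f_1\circ\cdots\circ f_5$ give a self map $F$ of $\bP^1_\K$ of degree $D$, where
$32\leq D\leq d^5$. The average of $h(F(x))$ over $S$ is $c$. In particular
$h(F(x))\leq 2c$ on an infinite internal set. By Corollary \ref{cor:map} and
Lemma \ref{lem:compare}, we may choose the coordinate on the source so that $F$
is defined over $\K_c$ and
\[
h(x)\leq h(F(x))/D+O(c) \quad\text{uniformly for } x\in\bP^1(\K).
\]

Apply Proposition \ref{prop:fibre}(1) with $\kappa=3$, $r=2$ and $\ep=1/D$, so
that $z$ is the cross ratio. For $(x_1,\ldots,x_{4l})=(\tau_1,\ldots,\tau_l)$
outside a proper closed subset $Z$ of $(\bP^1)^{4l}$, we get
\begin{equation} \label{eq:cross}
\sum_{j=1}^{l}h(z(\tau_j))\leq\frac{4}{D}\sum_{i=1}^{4l}h(F(x_i))+C_1c ,
\end{equation}
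with $C_1$ real and independent of $l$. The height of a cross ratio is at most
the sum of the heights of its four arguments plus $O(1)$. So for tuples of
distinct points which lie in $Z$, inequality \eqref{eq:cross} still holds with an
additional term $O(c)$. Since $S$ is infinite, these form an infinitesimal
proportion of the $4l$-tuples of distinct points of $S$.

Now average over all such $4l$-tuples and divide by $l$. The average of
$h(z(\tau))$ over quadruples of distinct points of $S$ is then at most
\[
\frac{16}{D}\,c+\frac{C_1}{l}\,c+o(c),
\]
which is less than $2c/3$ for large $l$. Hence we can fix three of the four points
so that the average over the remaining one is less than $2c/3$. As a function of
the remaining point, $z$ is an element of $PGL(2,\K)$, and it sends the three
chosen points to $0$, $1$ and $\infty$, which have height $0$. Therefore
$\Psi_i(5)<2c_i/3$ for infinitely many $i$. This contradicts \eqref{eq:min}.
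\end{proof}

\begin{rem}
For $N>1$ the points may lie on proper subvarieties whose degree varies without
bound along the sequence, and the argument above does not control the heights
through such changes. Theorem \ref{thm:count}(1), applied to long composites,
gives a weaker statement. The image of the inverse limit at any level has
$O(e^{\ep c})$ points of height at most $c$, for every $\ep>0$ and uniformly in
the sequence.
\end{rem}

\vspace{2mm}
\emph{Acknowledgements.}
Several of the ideas used here are due to others. Uniform bounds were first
obtained from fibre powers by Caporaso, Harris and Mazur \cite{chm}; see also
Abramovich \cite{abramovich}. The global generation argument in Lemma
\ref{lem:adjoint} is Koll\'ar's \cite{kollar}, and the use of determinants on a
fibre power is modelled on Viehweg \cite{viehweg}. McKinnon \cite{mckinnon} used
Vojta's inequality to keep rational points apart and so to count them. The
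averaging over primes in Section \ref{sec:5} comes from Gallagher's larger sieve
\cite{gallagher}. The use of heights in an ultrapower goes back to Robinson and
Roquette \cite{rr}, and $\delta$ is the coarse dimension of Hrushovski
\cite{hrush}.

\end{document}
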